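\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\Exp}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}}

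\begin{document}

\title[Boundary image of random analytic functions]{The boundary image of random analytic functions: coverage of the complex plane by sums on the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the values taken by a random Taylor series on the unit circle. An unbounded series with independent, symmetric, square-summable coefficients almost surely converges to \emph{every} complex number, each on a subset of Hausdorff dimension one of every arc. For arbitrary independent rotationally invariant coefficients there is a trichotomy: on the circle the series converges uniformly, or nowhere, or to every complex number. The same trichotomy holds for the radial limits of every Gaussian Taylor series. No regularity or lacunarity is assumed. This is the random counterpart of a theorem of Paley and M.~Weiss, and it settles the boundary form of a question of Kahane.
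\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the boundary values of random Taylor series
\begin{equation}\label{eq:F}
F(z)=\sum_{n\ge1}X_nz^n,
\end{equation}
where the $X_n$ are independent complex random variables that are symmetric, meaning that $X_n$ and $-X_n$ have the same law. In the classical examples $X_n=c_n\xi_n$, with $c_n$ deterministic and $\xi_n$ independent random signs, Steinhaus variables (uniform on the unit circle), or standard complex Gaussians. In the last case $F$ is a Gaussian analytic function (GAF). In the last two cases the law of each $X_n$ is rotationally invariant.

Whether a Taylor series takes every complex value can be asked inside the unit disk $\D$, or on its boundary. Both questions go back to Paley \cite{Pal33}, who considered Hadamard lacunary series. Such a series, if unbounded, takes every value in $\D$ \cite{Mur81}. If moreover its coefficients tend to zero, then every complex number is its sum at some point of the circle. The latter statement is known as Paley's theorem, and was proved by M.~Weiss \cite{Wei59}.

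For random series, attention has gone to the interior question. When the radius of convergence is $1$ and $\sum|X_n|^2=\infty$, Nazarov, Nishry and Sodin \cite{NNS14} proved that $F(\D)=\C$. Kahane asked whether every GAF is either continuous on $\overline\D$ or onto $\C$ (see \cite[Section 1]{NP24}). Nishry and Paquette \cite{NP24} proved this for regularly varying variances. They also proved that unbounded series with i.i.d.\ rotationally invariant multipliers $\xi_n$ of finite variance have dense image.

We take up the boundary question. Put $\T=\R/\Z$ and $e(\theta)=e^{2\pi i\theta}$, and let
\begin{equation}\label{eq:partial}
S_t(\theta)=\sum_{n\le t}X_ne(n\theta),\qquad t\ge1 .
\end{equation}
Let $E$ be the set of $\theta$ for which a finite limit $S_\infty(\theta)=\lim_{t\to\infty}S_t(\theta)$ exists, and let
\[
E_w=\{\theta\in E: S_\infty(\theta)=w\}.
\]
Arcs are open and nonempty, $\T$ counts as an arc, and $\dim$ is Hausdorff dimension. Our first result is Paley's theorem for random series.

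\begin{theorem}\label{thm:H2}
Suppose that, almost surely, $\sum|X_n|^2<\infty$ and $F$ is unbounded on $\D$. Then almost surely
\[
\dim(E_w\cap I)=1\qquad\text{for every $w\in\C$ and every arc $I$.}
\]
\end{theorem}

\begin{remark}
The exceptional null event does not depend on $w$. By Billard's theorem \cite[Chap.~5]{Kah85}, a series \eqref{eq:F} that is almost surely bounded is almost surely uniformly convergent on $\overline\D$. So for square-summable coefficients, either $F$ is continuous on $\overline\D$ or its sums on the circle fill the plane. By Abel's theorem every sum is a nontangential limit of $F$. In particular the density theorem of \cite{NP24} follows, now for all symmetric coefficients.
\end{remark}

When $\sum|X_n|^2=\infty$, the series diverges almost everywhere, and $E$ may be empty. Dvoretzky and Erd\H os \cite{DE59} showed that $E=\emptyset$ for random signs with $|c_n|\ge n^{-1/2}$. Michelen and Sawhney \cite{MS25}, solving a problem of Erd\H os, showed that $\dim E=1$ for random signs with complex $c_n=o(n^{-1/2})$. These results do not describe the sums. We prove that one point of convergence already forces all possible sums to occur.

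\begin{theorem}\label{thm:tri}
Let the $X_n$ be independent and rotationally invariant. Then exactly one of the following holds almost surely.
\begin{enumerate}
\item[(i)] The series converges uniformly on $\T$.
\item[(ii)] The set $E$ is empty.
\item[(iii)] For every $w\in\C$ and every arc $I$, the set $E_w\cap I$ is nonempty and $\dim(E_w\cap I)=\dim(E\cap I)$.
\end{enumerate}
\end{theorem}

There is no assumption here on moments, decay or regularity. For GAFs we can also treat radial limits, which do not require the terms of the series to tend to zero. For this we replace the partial sums by the \emph{radial family}
\begin{equation}\label{eq:radial}
S_t(\theta)=F\bigl((1-\tfrac1t)e(\theta)\bigr),\qquad t\ge1 .
\end{equation}

\begin{theorem}\label{thm:radial}
Let $F$ be any GAF with radius of convergence $1$. The trichotomy of Theorem \ref{thm:tri} holds with $E$ and $E_w$ defined by the radial family. Thus, almost surely, $F$ is continuous on $\overline\D$, or has no finite radial limit, or has every complex number as a radial limit in every arc.
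\end{theorem}

For random signs outside the square-summable range, our result involves a deterministic exceptional set of angles.

\begin{theorem}\label{thm:signs}
Let $X_n=\pm c_n$ with $c_n\to0$ and $\sum|c_n|^2=\infty$. There is a deterministic Lebesgue-null Borel set $Z\subset\T$ such that almost surely, for every $w\in\C$ and every arc $I$ meeting $E\setminus Z$,
\[
E_w\cap I\neq\emptyset\qquad\text{and}\qquad \dim(E_w\cap I)\ge\dim\bigl((E\cap I)\setminus Z\bigr).
\]
If the $c_n$ are real and $|c_n|$ is nonincreasing, one can take $Z=\emptyset$. If $c_n=O(n^{-1/2})$, one can take $\dim Z=0$.
\end{theorem}

Combining Theorems \ref{thm:H2} and \ref{thm:signs} with the result of \cite{MS25} quoted above gives the following.

\begin{corollary}
If $X_n=\pm c_n$ with $c_n=o(n^{-1/2})$, then almost surely either the series converges uniformly on $\T$, or $\dim E_w=1$ for every $w\in\C$.
\end{corollary}

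The proofs allow us to prescribe the whole asymptotic path of the partial sums.

\begin{definition}\label{def:follow}
Let $g:\T\to\C$ and $\gamma:[0,\infty)\to\C$ be continuous. We write $\theta\in E(g,\gamma)$ if there are sequences $t_k\uparrow\infty$ and $\tau_k\uparrow\infty$, with $t_{k+1}\ge2t_k$, such that
\[
\sup\bigl\{|S_t(\theta)-g(\theta)-\gamma(\tau)| : t_k\le t\le t_{k+1},\ \tau_k\le\tau\le\tau_{k+1}\bigr\}\xrightarrow[k\to\infty]{}0 .
\]
\end{definition}

Thus $E_w=E(0,\gamma)$ for $\gamma\equiv w$, while $E(g,0)$ is the set of solutions of $S_\infty(\theta)=g(\theta)$.

\begin{theorem}\label{thm:curves}
Theorems \ref{thm:H2}, \ref{thm:tri}, \ref{thm:radial} and \ref{thm:signs} hold with $E_w$ replaced by $E(g,\gamma)$, simultaneously for all $g$ and $\gamma$, provided the equality in \textup{(iii)} is replaced by $\ge$.
\end{theorem}

\begin{corollary}\label{cor:cluster}
Under the hypotheses of Theorem \ref{thm:H2}, almost surely every nonempty closed connected subset $K$ of the Riemann sphere is the set of limit points of $F(re(\theta))$, $r\uparrow1$, for a set of $\theta$ of dimension one in every arc.
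\end{corollary}

Taking $K$ to be the whole sphere answers the question on dense radial images that closes \cite[Section 1.2]{NP24}.

\subsection{Proof strategy}

There are uncountably many targets and no available rate of convergence. We therefore reduce everything to a countable family of almost sure statements.

\head{Homing.} Suppose that near every point of convergence there is another one, at which the sum has moved by $\eps$ in a prescribed direction and no partial sum has moved by more than $A\eps$. Successive approximation then reaches every target. Only rational displacements are needed, so all targets are handled on one event.

\head{Square-summable coefficients.} Here the displacement comes from unboundedness. We cut from the tail a block whose expected maximum near the current angle is of order $\eps$, and move to a point where this block is large in the right direction. To obtain the dimension, we do this inside translates of a Cantor set of dimension $1/M$. The circle is a sum of $M$ such sets, and a subadditivity inequality shows that one of them still detects the unboundedness.

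\head{Resampling.} When the variance is infinite we know nothing about where the series converges. Instead of moving the angle, we move the coefficients. Resampling a small fraction of a distant block preserves the law of the series and preserves convergence at a given angle. It also displaces the sum by a nearly Gaussian amount of size $\eps$. So a series having a point of convergence can be turned, with probability bounded below, into one having the desired displaced point. On the other hand, a measurable event is almost insensitive to changes in distant coordinates. Hence the original series already had such a point.

\subsection{Discussion}

Steering by successive approximation is the method of \cite{Wei59}, and of Kahane, M.~Weiss and G.~Weiss \cite{KWW63}, who extended Paley's theorem for lacunary series. Rohde \cite{Roh93} obtained curve-following on sets of dimension one for little Bloch functions having radial limits almost nowhere. The series of Theorem \ref{thm:H2} have radial limits almost everywhere, and need not be Bloch functions.

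From \cite{NP24} we take the term ``homing'', and the device of choosing an angle from one block so that the remaining tail is independent of it. The Paley--Zygmund and contraction arguments in Section \ref{sec:H2} belong to the standard theory of random series \cite{Kah85,LT91}. Bounding dimensions by intersection with a random set is the codimension method \cite[Chap.~9]{MP10}. The main new ingredients are the resampling argument and the use of sumsets to steer within thin sets.

A radial limit need not be attained in $\D$, and we make no claim about the interior form of Kahane's question. The two problems do behave differently. In \cite[Section 1.1]{NP24} it is asked for which of the regular GAFs studied there a single Stolz sector is mapped onto $\C$. Appendix \ref{app:stolz} shows that this happens for none of the square-summable ones.

The set $Z$ in Theorem \ref{thm:signs} consists of angles at which the terms $c_ne(n\theta)$ are concentrated near one line through the origin. We have not been able to remove it in general.

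\begin{question}
Can one always take $Z=\emptyset$ in Theorem \ref{thm:signs}?
\end{question}

\subsection{Organization}
Section \ref{sec:homing} contains the deterministic homing argument. Section \ref{sec:H2} proves Theorem \ref{thm:H2}. Section \ref{sec:resampling} develops the resampling argument, and Section \ref{sec:tri} deduces Theorems \ref{thm:tri}, \ref{thm:radial} and \ref{thm:signs}. Each theorem is proved for the sets $E(g,\gamma)$, which proves Theorem \ref{thm:curves} at the same time. Appendix \ref{app:stolz} treats Stolz sectors.

\section{Homing}\label{sec:homing}

Nothing in this section is random. Let $(S_t)_{t\ge1}$ be complex functions on $\T$ such that $\{S_t:t\le T\}$ is equicontinuous for each finite $T$. Both \eqref{eq:partial} and \eqref{eq:radial} are of this kind. Define $E$, $S_\infty$ and $E(g,\gamma)$ as before, and put
\[
S_{m,t}=S_t-S_m,\qquad d(\theta,\theta')=\sup_{t\ge1}|S_t(\theta)-S_t(\theta')| .
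\]

\begin{definition}
Let $A\ge1$. A set $Y\subset E$ is \emph{$A$-steerable} if, for every $\theta\in Y$ and every nonzero $v\in\Q+i\Q$, there is a sequence $\theta_i\to\theta$ in $Y$ with
\begin{equation}\label{eq:steer}
\limsup_{i}d(\theta_i,\theta)\le A|v|,\qquad
\liminf_{i}\Re\bigl(\bar v\,(S_\infty(\theta_i)-S_\infty(\theta))\bigr)\ge|v|^2 .
\end{equation}
\end{definition}

\begin{proposition}\label{prop:homing}
If $Y$ is $A$-steerable and the arc $I$ meets $Y$, then $E(g,\gamma)$ meets $I\cap\overline Y$ for all $g$ and $\gamma$.
\end{proposition}

\begin{proof}
Replacing $S_t$ by $S_t-g$ does not affect \eqref{eq:steer}, so we assume $g=0$. Let $q=(1-A^{-2})^{1/2}<1$.

\head{One step.} Let $\theta\in Y$, $y\in\C$ and $\eta>0$, and put $r=|y-S_\infty(\theta)|$. We claim that there are points $\theta'\in Y$, arbitrarily close to $\theta$, with
\begin{equation}\label{eq:step}
d(\theta',\theta)\le r+\eta,\qquad |S_\infty(\theta')-y|\le qr+\eta .
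\end{equation}
Choose a nonzero $v\in\Q+i\Q$ with $A^2v$ within $\eta/4$ of $y-S_\infty(\theta)$, and take $\theta_i$ as in \eqref{eq:steer}. The differences $\Delta_i=S_\infty(\theta_i)-S_\infty(\theta)$ satisfy $|\Delta_i|\le d(\theta_i,\theta)$. Therefore
\[
\limsup_i|\Delta_i-A^2v|^2\le A^2|v|^2-2A^2|v|^2+A^4|v|^2=q^2|A^2v|^2 .
\]
Since $A|v|\le|A^2v|\le r+\eta/4$, the point $\theta'=\theta_i$ satisfies \eqref{eq:step} for all large $i$.

\head{Iteration.} As $\gamma$ is uniformly continuous on bounded intervals, there are $\tau_k\uparrow\infty$ with $\operatorname{diam}\gamma([\tau_k,\tau_{k+1}])\to0$. Put $y_k=\gamma(\tau_k)$. Take $\theta_0\in Y\cap I$, and $\delta>0$ such that $I$ contains all points within distance $2\delta$ of $\theta_0$. Set $t_{-1}=1$.

Given $\theta_k\in Y$, let $r_k=|y_k-S_\infty(\theta_k)|$, and choose $t_k\ge2t_{k-1}$ such that
\[
|S_t(\theta_k)-S_\infty(\theta_k)|\le2^{-k}\qquad\text{for }t\ge t_k .
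\]
Apply \eqref{eq:step} with $y=y_k$ and $\eta=2^{-k}$ to obtain $\theta_{k+1}\in Y$, so close to $\theta_k$ that
\[
|\theta_{k+1}-\theta_k|\le2^{-k}\delta,\qquad \sup_{t\le t_k}|S_t(\theta_{k+1})-S_t(\theta_k)|\le2^{-k}.
\]
Then $r_{k+1}\le qr_k+2^{-k}+|y_{k+1}-y_k|$, so $r_k\to0$. The points $\theta_k$ converge to some $\theta_*\in I\cap\overline Y$. For $t_k\le t\le t_{k+1}$,
\begin{align*}
|S_t(\theta_*)-y_k|&\le\sum_{j>k}|S_t(\theta_{j+1})-S_t(\theta_j)|+d(\theta_{k+1},\theta_k)+|S_t(\theta_k)-y_k|\\
&\le2^{-k}+(r_k+2^{-k})+(2^{-k}+r_k).
\end{align*}
This tends to zero, so $\theta_*\in E(0,\gamma)$.
\end{proof}

The next lemma passes from partial sums to radii.

\begin{lemma}\label{lem:abel}
If $\theta\in E(g,\gamma)$ for the partial sums, then $\theta\in E(g,\gamma)$ for the radial family.
\end{lemma}

\begin{proof}
Let $S_t$ denote the partial sums at $\theta$, with $S_0=0$. Their oscillation on $[t_k,t_{k+1}]$ tends to zero and $t_{k+1}\ge2t_k$, so their oscillation on $[t,2t]$ tends to zero. Hence $|S_n-S_t|\le C(1+|\log\frac{n+1}{t}|)$ for all $n\ge0$ and $t\ge1$. Also $S_n-S_t\to0$ as $t\to\infty$, uniformly for $n/t$ in a compact subset of $(0,\infty)$. It follows that
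\[
F\bigl((1-\tfrac1t)e(\theta)\bigr)-S_t=\frac1t\sum_{n\ge0}(1-\tfrac1t)^n(S_n-S_t)\longrightarrow0 .\qedhere
\]
\end{proof}

\section{Square-summable coefficients}\label{sec:H2}

In this section $S_t$ denotes the partial sums. Until the proof of Theorem \ref{thm:H2} we assume that $X_n=c_n\xi_n$, where the $\xi_n$ are random signs, $\sum|c_n|^2<\infty$, and $F$ is almost surely unbounded. Put $\sigma_m^2=\sum_{n>m}|c_n|^2$.

For integers $M\ge2$, $1\le r\le M$ and $j\ge0$, define the countable set
\[
G_{M,r}^j=\Bigl\{\sum_{l\in L}2^{-l}: L\text{ a finite subset of }\{l>j:\ l\equiv r \bmod M\}\Bigr\}\subset\T,
\]
and write $G_{M,r}=G^0_{M,r}$. The main result of the section is the following.

\begin{proposition}\label{prop:H2}
There is an absolute constant $A$ with the following property. For every $M$ there is an $r$ such that, for almost every $x\in\T$, the set $x+G_{M,r}$ is almost surely $A$-steerable.
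\end{proposition}

We use three standard inequalities, all in \cite{LT91}. For vectors $f_k$ in a complex normed space and complex numbers $|\lambda_k|\le1$, the contraction principle gives
\begin{equation}\label{eq:contraction}
\Exp\Bigl\|\sum_k\xi_k\lambda_kf_k\Bigr\|\le2\,\Exp\Bigl\|\sum_k\xi_kf_k\Bigr\| .
\end{equation}
The inequalities of L\'evy and Kahane give, with $C$ absolute,
\begin{equation}\label{eq:levy}
\Exp\max_n\Bigl\|\sum_{k\le n}\xi_kf_k\Bigr\|^2\le C\Bigl(\Exp\Bigl\|\sum_k\xi_kf_k\Bigr\|\Bigr)^2 .
\end{equation}
Finally, for a bounded set $T\subset\R^N$ and $1$-Lipschitz functions $\phi_k$ vanishing at $0$, \cite[Theorem 4.12]{LT91} gives
\begin{equation}\label{eq:talagrand}
\Exp\sup_{y\in T}\Bigl|\sum_k\xi_k\phi_k(y_k)\Bigr|\le2\,\Exp\sup_{y\in T}\Bigl|\sum_k\xi_ky_k\Bigr| .
\end{equation}

\subsection{Unboundedness on a thin set}

For nonempty $H\subset\T$ and integers $0\le m<n$, let
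\[
\Phi_{m,n}(H)=\Exp\sup_{\theta\in H}|S_{m,n}(\theta)| ,
\]
where $S_0=0$.

\begin{lemma}\label{lem:sumset}
We have $\Phi_{m,n}(x+H)\le2\Phi_{m,n}(H)$ for all $x$. Moreover, with $C$ absolute,
\[
\Phi_{m,n}(H+H')\le C\bigl(\Phi_{m,n}(H)+\Phi_{m,n}(H')\bigr).
\]
\end{lemma}

\begin{proof}
The first bound is \eqref{eq:contraction}. For the second, \eqref{eq:contraction} lets us replace $c_k$ by $|c_k|$, and we discard the terms with $c_k=0$. Expand $e(k(s+s'))$ into four products $\alpha_k(s)\beta_k(s')$, where each factor is $\cos(2\pi k\,\cdot)$ or $\sin(2\pi k\,\cdot)$. The function $\phi_k(y)=\min(y^2,4c_k^2)/(4c_k)$ is $1$-Lipschitz, and
\[
c_k\alpha_k(s)\beta_k(s')=\phi_k\bigl(c_k\alpha_k(s)+c_k\beta_k(s')\bigr)-\phi_k\bigl(c_k\alpha_k(s)-c_k\beta_k(s')\bigr).
\]
The sum $\sum_k\xi_kc_k\alpha_k(s)$ is the real or imaginary part of $S_{m,n}(s)$, and likewise for $\beta_k$. By \eqref{eq:talagrand}, each of the eight resulting terms contributes at most $2(\Phi_{m,n}(H)+\Phi_{m,n}(H'))$.
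\end{proof}

\begin{lemma}\label{lem:thin}
For every $M$ there is an $r$ such that $\sup_n\Phi_{m,n}(G^j_{M,r})=\infty$ for all $m$ and $j$.
\end{lemma}

\begin{proof}
If $\Phi_{0,n}(\T)$ were bounded in $n$, Fatou's lemma and the maximum principle would show that $F$ is almost surely bounded. The sum $G_{M,1}+\dots+G_{M,M}$ contains all dyadic rationals, so it is dense. By Lemma \ref{lem:sumset}, $\sup_n\Phi_{0,n}(G_{M,r})=\infty$ for some $r$. The set $G_{M,r}$ is a finite union of translates of $G^j_{M,r}$, and the first $m$ terms of the series contribute a bounded amount. The claim follows.
\end{proof}

\subsection{Proof of steerability}

\begin{proof}[Proof of Proposition \ref{prop:H2}]
Take $r$ from Lemma \ref{lem:thin}, and drop $M$ and $r$ from the notation. Since $G$ is countable, $x+G\subset E$ almost surely, for every $x$.

Fix a nonzero $v\in\Q+i\Q$, and put $u=v/|v|$ and $\eps=10|v|$. It suffices to show the following: for almost every $\theta$, almost surely there are $s_i\in G^{j_i}$, with $j_i\to\infty$, such that the points $\theta+s_i$ satisfy \eqref{eq:steer} along a subsequence. Indeed, for almost every $x$ this applies to all $v$ and all $\theta=x+s$ with $s\in G$, and $s+s_i\in G$ once $i$ is large.

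\head{The blocks.} Choose deterministic integers $m_1<n_1\le m_2<n_2\le\cdots$ and $j_i\uparrow\infty$ as follows. First take $m_i$ with $\sigma_{m_i}\le2^{-i}\eps$. Then take $j_i$ with
\begin{equation}\label{eq:ji}
2\pi\,2^{-j_i}\sum_{k\le m_i}k|c_k|\le1/i ,
\end{equation}
and put $H_i=G^{j_i}$. Finally, let $n_i$ be the first $n$ with $\Phi_{m_i,n}(H_i)\ge\eps$, which exists by Lemma \ref{lem:thin}. Since $|c_{n_i}|\le\eps$,
\[
\eps\le\Phi_{m_i,n_i}(H_i)\le2\eps .
\]
Write $P_i=S_{m_i,n_i}$, and define
\[
U_i(\theta)=\sup_{s\in H_i}\bigl|\Re\bigl(\bar uP_i(\theta+s)\bigr)\bigr|,\qquad
W_i(\theta)=\sup_{s\in H_i}\max_{m_i<n\le n_i}|S_{m_i,n}(\theta+s)| .
\]
Then $U_i\le W_i$. By \eqref{eq:levy} and Lemma \ref{lem:sumset}, $\Exp W_i(\theta)^2\le K\eps^2$ for an absolute constant $K\ge1$.

\head{Every direction is available.} For an arc $J$,
\[
\frac1{|J|}\int_J2e(-k\theta)\Re\bigl(\bar uc_ke(k(\theta+s))\bigr)\dd\theta
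=\bar uc_ke(ks)+\frac{u\bar c_ke(-ks)}{|J|}\int_Je(-2k\theta)\dd\theta .
\]
The last term has modulus at most $|c_k|/(k|J|)$. Multiply by $\xi_k$, sum over $m_i<k\le n_i$, take the supremum over $s\in H_i$, and take expectations. Applying \eqref{eq:contraction} with $\lambda_k=e(-k\theta)$, we get
\[
\eps\le\Phi_{m_i,n_i}(H_i)\le\frac4{|J|}\int_J\Exp U_i(\theta)\dd\theta+\frac1{|J|}\sum_{k>m_i}\frac{|c_k|}k .
\]
The last sum tends to zero by the Cauchy--Schwarz inequality, and the functions $\Exp U_i$ are uniformly bounded. By the reverse Fatou lemma, $\limsup_i\Exp U_i$ has mean at least $\eps/4$ on every arc. Hence it is at least $\eps/4$ almost everywhere.

Fix a $\theta$ at which this holds, and consider the infinitely many $i$ with $\Exp U_i(\theta)\ge\eps/5$. Since $\Exp[W_i;\,W_i>20K\eps]\le\eps/20$, for these $i$ we have
\[
\frac\eps5\le\frac\eps{10}+20K\eps\,\Pr\Bigl(U_i>\frac\eps{10},\ W_i\le20K\eps\Bigr)+\frac\eps{20}.
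\]
Reversing all signs in the block preserves $W_i$. So the event
\[
\mathcal G_i=\bigl\{W_i(\theta)\le20K\eps\bigr\}\cap\bigl\{\Re\bigl(\bar uP_i(\theta+s)\bigr)>|v|\text{ for some }s\in H_i\bigr\}
\]
has probability at least $1/(800K)$ for these $i$. The events $\mathcal G_i$ are independent, so almost surely infinitely many occur.

\head{The remaining terms.} On $\mathcal G_i$, let $s_i$ be the first admissible $s$ in a fixed enumeration of $H_i$. Otherwise let $s_i=0$. Then $s_i$ depends only on the signs in the $i$-th block, so Doob's inequality gives
\[
\Exp\sup_{n\ge n_i}|S_{n_i,n}(\theta+s_i)|^2\le4\sigma_{n_i}^2,\qquad
\Exp\sup_{n\ge m_i}|S_{m_i,n}(\theta)|^2\le4\sigma_{m_i}^2 .
\]
These bounds are summable, so both suprema tend to zero almost surely. By \eqref{eq:ji}, also $\max_{n\le m_i}|S_n(\theta+s_i)-S_n(\theta)|\le1/i$. Therefore, along those $i$ for which $\mathcal G_i$ occurs,
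\[
d(\theta+s_i,\theta)\le20K\eps+o(1),\qquad S_\infty(\theta+s_i)-S_\infty(\theta)=P_i(\theta+s_i)+o(1).
\]
This is \eqref{eq:steer} with $A=200K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:H2}]
Let $\mathcal S$ be the set of coefficient sequences with the following property: for every $M$ there is an $r$ such that $x+G_{M,r}$ is $A$-steerable for almost every $x$. Since $G_{M,r}$ is countable, steerability is a Borel condition on the pair (sequence, $x$), and $\mathcal S$ is Borel.

By symmetry, $(X_n)$ has the law of $(\xi_nX_n)$, where the $\xi_n$ are random signs independent of $(X_n)$. Conditionally on $(X_n)$, the standing assumptions of this section hold almost surely with $c_n=X_n$. Proposition \ref{prop:H2} and Fubini's theorem give $\Pr((X_n)\in\mathcal S)=1$.

Fix a sequence in $\mathcal S$, an arc $I$, a pair $(g,\gamma)$ and an integer $M$. Put $B=E(g,\gamma)\cap I$ and $G=G_{M,r}$. Since $0\in G$, Proposition \ref{prop:homing} shows that $B$ meets $x+\overline G$ for almost every $x\in I$. So $B-\overline G$ has outer measure at least $|I|$.

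The set $\overline G$ is covered by $2^{\lceil j/M\rceil}$ closed arcs of length $2^{-j}$. Hence $|J-\overline G|\le C|J|^{1-1/M}$ for every arc $J$. Every cover of $B$ by arcs $J_l$ therefore satisfies $\sum_l|J_l|^{1-1/M}\ge|I|/C$. Thus $\dim B\ge1-1/M$, and $M$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cluster}]
Fix a point of $K$. By connectedness, for each $k$ there is a finite chain in $K$ that starts and ends at this point, has spherical steps at most $1/k$, and is $1/k$-dense in $K$. Concatenate these chains, move their points slightly to avoid $\infty$, and join consecutive points by short arcs in $\C$. This gives a curve $\gamma$ whose limit set is $K$. By Lemma \ref{lem:abel}, the radial limit set of $F$ is $K$ at every $\theta\in E(0,\gamma)$. We have just shown that $E(0,\gamma)$ has dimension one in every arc.
\end{proof}

\section{Resampling}\label{sec:resampling}

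In this section $(S_t)$ is either the family of partial sums or the radial family. We regard it as a function of the coefficient sequence $x\in\C^\N$, restricted in the radial case to sequences with radius of convergence at least $1$. Let $\mu$ be the law of $X=(X_n)$, and let $Z\subset\T$ be a deterministic Borel set.

Consider the following data: a compact set $\Gamma\subset\T$, an arc $I$ with rational endpoints, an integer $m\ge1$, and a nonzero $v\in\Q+i\Q$. Put $\eps=|v|$, $u=v/|v|$ and $Y=(E\cap\Gamma)\setminus Z$. Define two sets of sequences:
\begin{align*}
\cA&=\Bigl\{x:\ \exists\,\theta\in Y\cap I,\ \sup_{t\ge m}|S_{m,t}(\theta)|\le\eps\Bigr\},\\
\cB&=\Bigl\{x:\ \exists\,\theta\in Y\cap I,\ \sup_{t\ge m}|S_{m,t}(\theta)|\le102\eps,\ \Re\bigl(\bar uS_{m,\infty}(\theta)\bigr)\ge2\eps\Bigr\}.
\end{align*}
They are projections of Borel sets, so they are analytic and universally measurable. The same is true jointly in $(x,\Gamma)$, with $\Gamma$ ranging over the Polish space of compact subsets of $\T$. Our aim is to verify the condition
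\begin{equation}\label{eq:P}
\mu(\cA\setminus\cB)=0\qquad\text{for every choice of the data.}
\end{equation}

\begin{proposition}\label{prop:transfer}
Assume \eqref{eq:P}. Then almost surely, for every arc $I$ meeting $E\setminus Z$ and all $g$ and $\gamma$, the set $E(g,\gamma)\cap I$ is nonempty and has dimension at least $\dim((E\cap I)\setminus Z)$.
\end{proposition}

\begin{proof}
Fix $\Gamma$. Almost surely, $X\notin\cA\setminus\cB$ for all of the countably many triples $(I,m,v)$. On this event $Y$ is $103$-steerable. Indeed, given $\theta\in Y$ and $v$, choose $m$ with $\sup_{t\ge m}|S_{m,t}(\theta)|\le\eps$, and choose rational arcs $I_i$ shrinking to $\theta$. For each $I_i$ we have $X\in\cA$, hence $X\in\cB$, and this yields a point $\theta_i\in Y\cap I_i$. By equicontinuity, $\sup_{t\le m}|S_t(\theta_i)-S_t(\theta)|\to0$. So \eqref{eq:steer} holds with $A=103$.

Taking $\Gamma=\T$ and applying Proposition \ref{prop:homing} proves that the sets in question are nonempty.

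For the dimension we use fractal percolation \cite[Theorem 9.5]{MP10}. For each $\beta\in(0,1)$ it provides a random compact set $\Gamma_\beta\subset\T$, which we take independent of $X$, with two properties. It meets each Borel set of dimension greater than $\beta$ with positive probability. It meets an arc $J$ with probability at most $C|J|^\beta$, and so it almost surely misses any given set of dimension less than $\beta$.

By the first paragraph and Fubini's theorem, almost every $X$ has the following property: for all rational $\beta$ and almost every $\Gamma_\beta$, the set $(E\cap\Gamma_\beta)\setminus Z$ is $103$-steerable. Fix such an $X$, any $I$, $g$ and $\gamma$, and a rational $0<\beta<\dim((E\cap I)\setminus Z)$. With positive probability $\Gamma_\beta$ meets $(E\cap I)\setminus Z$. By Proposition \ref{prop:homing}, it then meets $E(g,\gamma)\cap I$. Hence this set has dimension at least $\beta$.
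\end{proof}

We verify \eqref{eq:P} by the following form of the zero--one law.

\begin{lemma}\label{lem:stable}
Let $X^{(j)}$ be constructed from $X$ and independent auxiliary randomness. Suppose that each $X^{(j)}$ has law $\mu$, and that $X^{(j)}\to X$ coordinatewise in probability. If
\[
\liminf_{j\to\infty}\Pr\bigl(X^{(j)}\in\cB\mid X=x\bigr)>0\qquad\text{for $\mu$-almost every }x\in\cA,
\]
then $\mu(\cA\setminus\cB)=0$.
\end{lemma}

\begin{proof}
For every bounded continuous function $f$ on $\C^\N$,
\[
\Pr\bigl(X\notin\cB,\ X^{(j)}\in\cB\bigr)\le2\|f-\mathbf 1_\cB\|_{L^1(\mu)}+\Exp|f(X^{(j)})-f(X)| .
\]
The last term tends to zero, and such functions are dense in $L^1(\mu)$. So the left side tends to zero. By Fatou's lemma,
\[
\int_{\cA\setminus\cB}\liminf_{j}\Pr\bigl(X^{(j)}\in\cB\mid X=x\bigr)\dd\mu(x)=0 .\qedhere
\]
\end{proof}

\subsection{Partial sums}

\begin{lemma}\label{lem:partial}
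Let $X_n=c_n\xi_n$ with $c_n\to0$, where the $\xi_n$ are random signs or Steinhaus variables. Put $\kappa=\Exp\xi_n^2$, which is $1$ or $0$ respectively. Let $B_j$ be finite intervals of integers such that $\min B_j\to\infty$ and $V_j=\sum_{n\in B_j}|c_n|^2\to\infty$. Then \eqref{eq:P} holds for the partial sums, with
\begin{equation}\label{eq:Z}
Z=\Bigl\{\theta:\ \kappa\Bigl|\sum_{n\in B_j}c_n^2e(2n\theta)\Bigr|>\frac{V_j}2\ \text{ for infinitely many }j\Bigr\}.
\end{equation}
\end{lemma}

\begin{proof}
Fix the data, and put $p=p_j=100\eps^2/V_j$. We consider only $j$ so large that $p\le\frac12$ and $\min B_j>m$. Let $\tilde X$ be an independent copy of $X$, and let the $\eta_n$ be independent Bernoulli variables of mean $p$. Define $X^{(j)}_n=\tilde X_n$ if $n\in B_j$ and $\eta_n=1$, and $X^{(j)}_n=X_n$ otherwise. Then $X^{(j)}$ has law $\mu$ and tends to $X$ coordinatewise.

Condition on $X=x\in\cA$, where $|x_n|=|c_n|$ for all $n$, and let $\theta$ be a point as in the definition of $\cA$. For $n\in B_j$,
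\[
X_n^{(j)}=(1-p)x_n+N_n,\qquad N_n=\eta_n\tilde X_n-(\eta_n-p)x_n .
\]
The $N_n$ are independent and centered, with $|N_n|\le2|c_n|$ and $\Exp|N_n|^2\le2p|c_n|^2$. The partial sums of the new series satisfy
\begin{equation}\label{eq:new}
S^{(j)}_{m,t}(\theta)=S_{m,t}(\theta)-p\sum_{n\in B_j,\,n\le t}x_ne(n\theta)+\sum_{n\in B_j,\,n\le t}N_ne(n\theta).
\end{equation}
The first term has modulus at most $\eps$. The second has modulus at most $2p\eps\le\eps$, since $B_j$ is an interval. By Kolmogorov's inequality, the probability that the third exceeds $100\eps$ in modulus for some $t$ is at most $2pV_j/(100\eps)^2=0.02$.

Let $R_j=\Re\bigl(\bar u\sum_{n\in B_j}N_ne(n\theta)\bigr)$. The two terms defining $N_n$ are uncorrelated, and $\theta\notin Z$. So for all large $j$,
\begin{align*}
\operatorname{Var}R_j&\ge p\sum_{n\in B_j}\Exp\bigl[\Re(\bar u\tilde X_ne(n\theta))\bigr]^2\\
&=\frac p2\Bigl(V_j+\kappa\Re\Bigl(\bar u^2\sum_{n\in B_j}c_n^2e(2n\theta)\Bigr)\Bigr)\ge\frac{pV_j}4=25\eps^2 .
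\end{align*}
The summands of $R_j$ tend to zero uniformly. By Lindeberg's central limit theorem, $\Pr(R_j\ge5\eps)\ge0.15$ for large $j$.

Hence, with probability at least $0.13$, \eqref{eq:new} gives
\[
\sup_{t\ge m}|S^{(j)}_{m,t}(\theta)|\le102\eps,\qquad\Re\bigl(\bar uS^{(j)}_{m,\infty}(\theta)\bigr)\ge3\eps .
\]
The new series converges at $\theta$, because only finitely many terms have changed. On this event $X^{(j)}\in\cB$, and Lemma \ref{lem:stable} applies.
\end{proof}

\subsection{Radial limits}

\begin{lemma}\label{lem:radial}
Let $F$ be a GAF with radius of convergence $1$ and $\sum|c_n|^2=\infty$. Then \eqref{eq:P} holds for the radial family, with $Z=\emptyset$.
\end{lemma}

\begin{proof}
Fix the data, let $\rho=\rho_j\uparrow1$, and put
\[
p=p_j=50\eps^2\Big/\sum_n|c_n|^2\rho^n .
\]
Then $p\to0$, and we consider only $j$ with $p\le1$. With $\tilde X$ an independent copy of $X$, define
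\[
X^{(j)}_n=(1-p\rho^n)X_n+b_n\tilde X_n,\qquad b_n^2=1-(1-p\rho^n)^2\in[p\rho^n,2p\rho^n].
\]
Again $X^{(j)}$ has law $\mu$ and tends to $X$ coordinatewise. The new function is
\[
F^{(j)}(z)=F(z)-pF(\rho z)+N(z),\qquad N(z)=\sum_nb_n\tilde X_nz^n .
\]
Both $F(\rho z)$ and $N(z)$ are analytic in a neighborhood of $\overline\D$.

Condition on $X=x\in\cA$, and let $\theta$ be a point as in the definition of $\cA$. Then $F^{(j)}$ has a radial limit at $\theta$. Since $F$ is bounded on this radius, $p\sup_{0\le r\le1}|F(\rho re(\theta))|\to0$. Also $N((1-\frac1m)e(\theta))\to0$ in probability, because $b_n^2\le2p$.

The complex Gaussian $N(e(\theta))$ has variance between $50\eps^2$ and $100\eps^2$. So $\Re(\bar uN(e(\theta)))\ge5\eps$ with probability at least $0.15$. By summation by parts, $\sup_r|N(re(\theta))|$ is at most the supremum of the moduli of the partial sums of $N(e(\theta))$. By Kolmogorov's inequality, this exceeds $100\eps$ with probability at most $0.01$.

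Thus, with probability at least $0.14-o(1)$,
\[
\sup_{t\ge m}|S^{(j)}_{m,t}(\theta)|\le102\eps,\qquad\Re\bigl(\bar uS^{(j)}_{m,\infty}(\theta)\bigr)\ge3\eps .
\]
On this event $X^{(j)}\in\cB$, and Lemma \ref{lem:stable} applies.
\end{proof}

\section{The trichotomy}\label{sec:tri}

\begin{proof}[Proof of Theorems \ref{thm:tri} and \ref{thm:radial}]
The three alternatives are mutually exclusive. By the zero--one law, $\sum|X_n|^2$ is almost surely finite or almost surely infinite, and $F$ is almost surely bounded on $\D$ or almost surely not.

Suppose first that $\sum|X_n|^2<\infty$. If $F$ is bounded, Billard's theorem gives (i). Otherwise Theorem \ref{thm:H2} gives (iii) for the partial sums, and Lemma \ref{lem:abel} gives it for the radial family.

Suppose now that $\sum|X_n|^2=\infty$. For an arc $I$, the event $\{E\cap I\neq\emptyset\}$ is analytic and is unchanged when finitely many coefficients are altered. So its probability is $0$ or $1$. By rotational invariance, this probability depends only on $|I|$. Since finitely many rotations of $I$ cover $\T$, either (ii) holds almost surely, or almost surely $E$ meets every arc. In the latter case, Proposition \ref{prop:transfer} reduces (iii) to condition \eqref{eq:P} with $Z=\emptyset$.

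For the radial family of a GAF, this condition is Lemma \ref{lem:radial}. For the partial sums, $E\ne\emptyset$ forces $X_n\to0$. Conditionally on the moduli $c_n=|X_n|$, we have a Steinhaus series with $c_n\to0$ and $\sum c_n^2=\infty$. Lemma \ref{lem:partial} applies with $\kappa=0$, so that $Z=\emptyset$. The sets $\cA$ and $\cB$ do not then depend on $(c_n)$, and integrating over the moduli gives \eqref{eq:P}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:signs}]
By Lemma \ref{lem:partial} and Proposition \ref{prop:transfer}, it remains to choose the intervals $B_j$ so that the set \eqref{eq:Z} is small.

\head{General coefficients.} Choose $B_j$ with $V_j\ge j^2$ and $|c_n|\le1$ on $B_j$. By Parseval's identity, $\sum_{B_j}c_n^2e(2n\theta)$ has squared $L^2$ norm at most $V_j$. So its modulus exceeds $V_j/2$ on a set of measure at most $4/j^2$. By the Borel--Cantelli lemma, $Z$ is null.

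\head{Monotone coefficients.} If the $c_n$ are real and $c_n^2$ is nonincreasing, summation by parts gives
\[
\Bigl|\sum_{n\in B_j}c_n^2e(2n\theta)\Bigr|\le\frac{c_1^2}{|\sin2\pi\theta|}.
\]
Hence $Z\subset\{0,\frac12\}$. Since $\sum c_n^2=\infty$, almost surely neither point lies in $E$. So $E\setminus Z=E$, and $Z$ may be replaced by the empty set.

\head{Coefficients of order $n^{-1/2}$.} Let $Q_k(\theta)=\sum_{2^k\le n<2^{k+1}}c_n^2e(2n\theta)$. Then $\|Q_k\|_2^2=O(2^{-k})$ and $\|Q_k'\|_\infty=O(2^k)$. Partition $\T$ into arcs of equal length, of order $2^{-k}k^{-2}$, on each of which $Q_k$ oscillates by at most $k^{-2}/2$. Those arcs that meet $\{|Q_k|>k^{-2}\}$ lie in $\{|Q_k|>k^{-2}/2\}$, a set of measure $O(k^42^{-k})$. So there are $O(k^6)$ of them.

It follows that the set of $\theta$ with $|Q_k(\theta)|>k^{-2}$ for infinitely many $k$ has dimension zero. Outside this set, $\sum_k|Q_k(\theta)|<\infty$. If each $B_j$ is a union of consecutive dyadic blocks, then $Z$ is contained in this set.
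\end{proof}

\appendix

\section{Stolz sectors}\label{app:stolz}

For $M>1$, let $T(\theta,M)=\{z\in\D:|e(\theta)-z|\le M(1-|z|)\}$. The estimate below is close in spirit to the square-function bounds of \cite{NP23}.

\begin{proposition}
Let $F$ be a GAF, put $b(n)=\sup_{k\ge n}k|c_k|^2$, and suppose that $\sum_nb(n)/n<\infty$. Then almost surely $F(T(\theta,M))$ has finite area for all $\theta$ and $M$.
\end{proposition}

For the critical-regular GAFs of \cite{NP24}, $n|c_n|^2$ is a regularly varying function of $\log(n+1)$ of negative index. Hence $b(n)\sim n|c_n|^2$ by \cite[Theorem 1.5.3]{BGT87}, and the hypothesis is equivalent to $\sum|c_n|^2<\infty$.

\begin{proof}
It suffices to treat a fixed integer $M$. Constants may depend on $M$ and $b(1)$. Put $N_l=2^{2^l}$, and for $l\ge1$ let
\[
R_l=\{z:\ N_{l+1}^{-1}<1-|z|\le N_l^{-1}\},\qquad h_l=b(N_{l-1})+N_{l-1}^{-1}.
\]
Since $b$ is nonincreasing, $\sum_l2^lh_l<\infty$. Splitting the frequencies at $N_{l-1}$ gives
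\[
\Exp|F'(z)|^2\le Ch_l(1-|z|)^{-2}\quad(z\in R_l),\qquad
\sup_n|c_n|^2\|nz^{n-1}\|^2_{L^2(R_l)}\le Ch_l .
\]

Let $\Lambda_l(\theta)$ be the norm of $F'$ in $L^2(R_l\cap T(\theta,M+4))$, with respect to area. The first bound gives $\Exp\Lambda_l(\theta)^2\le C2^lh_l$. Monomials are orthogonal on $R_l$, so the second bound shows that $\Lambda_l(\theta)$ is a $C\sqrt{h_l}$-Lipschitz function of the Gaussian sequence. By Gaussian concentration, for a large enough constant $C'$,
\[
\Pr\bigl(\Lambda_l(\theta)^2>C'2^lh_l\bigr)\le N_{l+1}^{-2}.
\]

Each set $R_l\cap T(\theta,M)$ is contained in $T(\theta',M+4)$ for some multiple $\theta'$ of $1/N_{l+1}$. A union bound and the Borel--Cantelli lemma now show that, almost surely for all large $l$,
\[
\sup_\theta\int_{R_l\cap T(\theta,M)}|F'|^2\le C'2^lh_l .
\]
Summing over $l$ gives $\int_{T(\theta,M)}|F'|^2<\infty$ for all $\theta$, and this integral bounds the area of the image.
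\end{proof}

\end{document}
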